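\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{sect}[theo]{}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\G{{\bf G}}
\def\T{{\bf T}}
\def\H{{\rm H}}
\def\CH{{\rm CH}}
\def\NS{{\rm NS}}
\def\Pic{{\rm Pic}}
\def\Br{{\rm Br}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\Gal{{\rm Gal}}
\def\GL{{\rm GL}}
\def\Sel{{\rm Sel}}
\def\Tr{{\rm Tr}}
\def\Fr{{\rm Fr}}
\def\ad{{\rm ad}}
\def\pr{{\rm pr}}
\def\reg{{\rm reg}}
\def\ord{{\rm ord}}
\def\rk{{\rm rk\,}}
\def\tors{{\rm tors}}
\def\cris{{\rm cris}}
\def\fl{{\rm fl}}
\def\O{{\mathcal O}}
\def\L{{\mathcal L}}
\def\N{{\mathcal N}}
\def\X{{\mathcal X}}
\def\ov{\overline}
\def\Ga{\Gamma}

\title[Torsion zero-cycles on surfaces]{Finiteness of torsion zero-cycles on some K3 surfaces and surfaces of general type}
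\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a K3 surface over $\Q$ of geometric Picard number $19$, such that the Galois group acts on its transcendental cohomology with determinant $1$. We prove that the torsion subgroup of the Chow group $\CH_0(X)$ is finite. We prove the same for explicit surfaces of general type over $\Q$ of arbitrarily large geometric genus. Both results are cases of a theorem on surfaces whose transcendental motive is made of adjoint motives of abelian varieties of $\GL_2$-type.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective and geometrically integral surface over a number field $k$. The Chow group of zero-cycles $\CH_0(X)$ is expected to be finitely generated, but even its torsion subgroup is poorly understood. Colliot-Th\'el\`ene and Raskind \cite{CR} and Salberger \cite{Sal} proved that this subgroup is finite when the geometric genus $p_g$ of $X$ is zero. For $p_g>0$ the analogous statement over $p$-adic fields is false \cite{AS}.

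We fix some notation. For an abelian group $B$ we write $B_\tors$ for the torsion subgroup, $B(p)$ for its $p$-primary part, and $B[p]$ for the subgroup killed by $p$. A statement holds for {\sl almost all} primes if it has finitely many exceptions. Put $\Ga=\Gal(\ov k/k)$ and $\ov X=X\times_k\ov k$, and let $\Ga_v$ be a decomposition group at a place $v$. Motives are taken modulo homological equivalence, with rational coefficients. We denote by $t(X)$ the summand of $h^2(X)(1)$ orthogonal to $\NS(\ov X)$, and by $V_\ell(X)$ its $\ell$-adic realization.

\smallskip
{\it Question $1$. Is $\CH_0(X)_\tors$ finite?}
\smallskip

One obstacle when $p_g>0$ is that the Picard number of the reduction $Y_v$ of $X$ can exceed that of $\ov X$ for infinitely many $v$. If $S$ is a finite set of places outside which $X$ has a smooth projective model, there is a boundary map
\begin{equation}\label{bd}
\partial:\H^1(X,{\mathcal K}_2)\longrightarrow\bigoplus_{v\notin S}\Pic(Y_v).
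\end{equation}
The known approaches to Question 1 go through the following one.

\smallskip
{\it Question $2$. Is the cokernel of $\partial$ a torsion group?}
\smallskip

We answer both questions positively in the next two situations.

\begin{theo}\label{t1}
Let $X$ be a K3 surface over $\Q$ such that $\NS(\ov X)$ has rank $19$ and $\Ga$ acts on $V_\ell(X)$ with determinant $1$. Then $\CH_0(X)_\tors$ is finite.
\end{theo}

\begin{theo}\label{t2}
Let $n\geq 7$ be a prime congruent to $3$ modulo $4$, and let $\tau$ be a non-zero integer with a prime factor not dividing $2n$. Let $D$ be the smooth projective curve over $\Q$ given by
$$y^n=\frac{(x-1)(x-\tau)^2}{(x+1)(x+\tau)^2}.$$
Let $G=\mu_n\rtimes\Z/2$ act on $D$ by $(x,y)\mapsto(x,\zeta y)$ and $(x,y)\mapsto(-x,1/y)$, and let $X$ be the minimal resolution of the quotient of $D\times D$ by the diagonal action of $G$. Then $X$ is a surface of general type over $\Q$ with $p_g=(n-1)/2$, and $\CH_0(X)_\tors$ is finite.
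\end{theo}

We say that an abelian variety $A$ over $k$ is {\sl of $\GL_2$-type without CM} if $\End(A)\otimes\Q$ contains a field $L$ of degree $\dim A$ which is its own centralizer in $\End(\ov A)\otimes\Q$. The trace-free $L$-linear endomorphisms of $h_1(A)$ then form a motive $\ad(A)$ of rank $3\dim A$. The two theorems are deduced from the following one.

\begin{theo}\label{t3}
Let $k$ be a Galois extension of $\Q$ of odd degree, and let $X$ be a smooth, projective and geometrically integral surface over $k$ with $\H^1(X,\O)=0$. Suppose that for some $m\geq1$ there is an isomorphism of motives over $k$
$$t(X)^{\oplus m}\simeq\ad(A_1)\oplus\dots\oplus\ad(A_r),$$
where the $A_i$ are of $\GL_2$-type without CM. If $k\neq\Q$, suppose also that every $A_i$ has odd dimension. Then the cokernel of $(\ref{bd})$ is torsion and $\CH_0(X)_\tors$ is finite.
\end{theo}

\begin{rema}
If a K3 surface of geometric Picard number $19$ has an elliptic fibration with a section over $\Q$, then exactly one of its quadratic twists satisfies the determinant condition. Thus Theorem \ref{t1} applies to surfaces parametrized by compact Shimura curves \cite{E}, whose transcendental lattices are anisotropic and do not come from elliptic curves. We do not treat non-trivial determinant. In that case a Frobenius element can act on $V_\ell(X)$ as a reflection, and our construction gives neither of the two new divisor classes on the reduction.
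\end{rema}

For the square of an elliptic curve over $\Q$, Question 2 was answered by Mildenhall \cite{Mi} and Flach \cite{Fl} by means of modular units. Langer and Saito \cite{LS} and Langer \cite{La} used this to prove finiteness results for $\CH_0(X)(p)$ when the curve is semistable. There are similar results for curves with complex multiplication \cite{LR}, for the elliptic modular surface of level four \cite{La2}, and for the Fermat quartic \cite{O}. Saito and Sato \cite{SS} deduced the finiteness of $\CH_0(X)(p)$ from a conjecture of Bloch and Kato, assuming $p\geq5$ and semistable reduction above $p$. All these results leave out some primes, and all the surfaces just listed have $p_g=1$.

We follow the plan of Langer and Saito, and bound a Selmer group by Flach's argument. Two further ingredients are needed. The first is a construction of elements of $K_1$ on the square of a compact Shimura curve over a totally real field. In place of a modular unit we use the ratio of the two pull-backs of a differential to a Hecke correspondence. Working over totally real fields also lets us reach the places of bad reduction. The Hecke invariance of the canonical class plays a related role in \cite{Q}, and a different analogue of Flach's classes on Shimura curves is studied in \cite{Wa}. The second ingredient is a local estimate, valid for every $p$ and every type of reduction, together with its version modulo $p$ for almost all $p$.

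Section \ref{s2} recalls the cohomological description of torsion cycles and contains the local estimates. The elements of $K_1$ are constructed in Section \ref{s3}. We prove Theorem \ref{t3} in Section \ref{s4}, and the other two theorems in Section \ref{s5}.

\section{Torsion cycles, $\H^3$ and local duality}\label{s2}

\begin{sect}\label{bloch}
Let $P$ be a smooth projective variety over a field. A {\sl chain} on $P$ is a finite sum of pairs $(Z,u)$, where $Z\subset P$ is an integral curve and $u$ is a non-zero rational function on $Z$. Let $M(P)$ be the group of chains with zero divisor, modulo tame symbols. This is the higher Chow group $\CH^{\dim P}(P,1)$, so it is functorial for correspondences. For our surface, $M(X)=\H^1(X,{\mathcal K}_2)$.

Write $N\H^3\subset\H^3$ for the subgroup of \'etale cohomology classes that vanish on a dense open set. By the work of Bloch and the Merkurjev--Suslin theorem (see \cite{CT}) there is an exact sequence
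\begin{equation}\label{e1}
0\to M(X)\otimes\Q_p/\Z_p\to N\H^3(X,\Q_p/\Z_p(2))\to\CH_0(X)(p)\to0 .
\end{equation}
The same theorem shows that $\H^3(k(X),\Z/p^n(2))$ injects into $\H^3(k(X),\Q_p/\Z_p(2))$. So a class with coefficients in $\Z/p^n(2)$ lies in $N\H^3$ as soon as its image with coefficients in $\Q_p/\Z_p(2)$ does.

Let $\X$ be a smooth projective model of $X$ over the ring of $S$-integers, where $S$ contains the places above $p$. We have the localization sequence
$$\H^3(\X,\Q_p/\Z_p(2))\to\H^3(X,\Q_p/\Z_p(2))\to\bigoplus_{v\notin S}\H^2(Y_v,\Q_p/\Z_p(1)).$$
On $M(X)\otimes\Q_p/\Z_p$ the residue map on the right is induced by $\pm\partial$, see \cite{LS,SS}. Let $\N\subset N\H^3(X,\Q_p/\Z_p(2))$ be the subgroup of classes with zero residues. It is a subquotient of $\H^3(\X,\Q_p/\Z_p(2))$, hence is cofinitely generated.
\end{sect}

\begin{lem}\label{onto}
If the cokernel of $\partial$ is torsion, then $\N\to\CH_0(X)(p)$ is surjective. In particular, $\CH_0(X)(p)$ is cofinitely generated.
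\end{lem}

\begin{proof}
The residue at $v$ of a class in $N\H^3$ vanishes at the generic point of $Y_v$. Since $\Br(Y_v)$ injects into the Brauer group of the function field, this residue lies in $\Pic(Y_v)\otimes\Q_p/\Z_p$. By assumption $\partial\otimes\Q_p/\Z_p$ is surjective. So all residues can be removed by subtracting an element of $M(X)\otimes\Q_p/\Z_p$, and we conclude by (\ref{e1}).
\end{proof}

\begin{sect}\label{local}
Assume from now on that $\H^1(X,\O)=0$. Let $R$ be $\Q_p$ or $\F_p$. {\sl When $R=\F_p$, we always exclude a finite set of primes $p$, which we enlarge when necessary.} Then $\ov X$ has no cohomology of odd degree with coefficients in $R$, and there is an orthogonal decomposition of Galois modules
$$H:=\H^2(\ov X,R(1))=(\NS(\ov X)\otimes R)\oplus V,$$
see \cite[Prop. 2.5]{SZ} for $R=\F_p$.

Let $v$ be a place above $p$, and let $K=k_v$. The Hochschild--Serre spectral sequence gives
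$$\H^3(X_K,R(1))=\H^1(K,H),\qquad \H^3(X_K,R(2))=\H^1(K,H(1)).$$
Up to sign, the cup-product of these two groups is the local Tate pairing. For $R=\F_p$ put $N_v=N\H^3(X_K,\F_p(2))$. For $R=\Q_p$ let $N_v$ be the span of the classes in $\H^3(X_K,\Z_p(2))$ whose reductions modulo all powers of $p$ lie in $N\H^3$. Let
$$\Lambda_v\subset\H^1(K,H)$$
be the orthogonal complement to $N_v$.

By Kummer theory, $\H^1(K,\NS(\ov X)\otimes R(1))$ is spanned by corestrictions of products of a divisor class and a constant. These lie in $N_v$, so that $\Lambda_v\subset\H^1(K,V)$. On the other hand, a class with support in a curve $Z\subset X_K$ is orthogonal to any class whose restriction to $Z$ is zero. Hence $\Lambda_v$ contains every class with coefficients in $\Z_p(1)$, respectively in $\mu_p$, that vanishes on all reduced curves in $X_K$. We now construct such classes.
\end{sect}

\begin{prop}\label{locQ}
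If $R=\Q_p$, then
$$\dim\Lambda_v\geq[K:\Q_p]\,p_g+\dim\H^0(K,H)-\dim D_\cris(H)^{\varphi=1}.$$
\end{prop}

\begin{proof}
Let $\mathcal Z$ be a projective $\O_K$-scheme with generic fibre $Z$. We work on the pro-\'etale site of the adic space of $Z$, see \cite{Sch}. Pull back the extension
$$0\to\Z_p(1)\to\varprojlim_{x\mapsto x^p}\widehat\O^\times\to\widehat\O^\times\to0$$
along the map $\widehat\O^+\to\widehat\O^\times$, $x\mapsto\exp(p^2x)$. This gives an extension ${\mathcal U}^+$ of $\widehat\O^+$ by $\Z_p(1)$, and so a map
$$\delta:\H^2({\mathcal Z},\O)\to\H^2(Z,\widehat\O^+)\to\H^3(Z,\Z_p(1))$$
which is functorial in $\mathcal Z$.

Take any flat projective model of $X_K$. The closure of a curve in this model has fibres of dimension $1$, so its group $\H^2(\O)$ is zero. Hence the image of $\delta$ vanishes on all curves. After inverting $p$ we obtain a $\Q_p$-linear map $\delta:\H^2(X_K,\O)\to\Lambda_v$, whose source has dimension $[K:\Q_p]\,p_g$. It remains to bound its kernel.

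Let $C$ be the completion of $\ov K$, and put ${\mathcal U}={\mathcal U}^+[1/p]$. Over $C$ our extension is the fundamental sequence
$$0\to\Q_p(1)\to U\to C\to0,\qquad U=(B_\cris^+)^{\varphi=p}.$$
The tensor product of this sequence with $W^j=\H^j(X_C,\Q_p)$ maps to the cohomology sequence of $0\to\Q_p(1)\to{\mathcal U}\to\widehat\O\to0$ on $X_C$. By the primitive comparison theorem \cite[Thm. 5.1]{Sch} we have $W^j\otimes C=\H^j(X_C,\widehat\O)$ for all $j$. It follows that $W^2\otimes U=\H^2(X_C,{\mathcal U})$. Moreover, the Hodge--Tate decomposition shows that $\H^2(X_K,\O)$ injects into $\H^2(X_C,\widehat\O)$.

An element of $\ker\delta$ lifts to $\H^2(X_K,{\mathcal U})$, so its image in $W^2\otimes C$ comes from $\H^0(K,W^2\otimes U)$. Thus $\ker\delta$ embeds into $\H^0(K,W^2\otimes U)/\H^0(K,H)$. Finally, $\H^0(K,W^2\otimes U)$ is contained in $D_\cris(W^2)^{\varphi=p}=D_\cris(H)^{\varphi=1}$.
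\end{proof}

\begin{prop}\label{locF}
If $R=\F_p$ and $\Br(Y_v)$ is finite, then
$$\dim\Lambda_v\geq[K:\Q_p]\,p_g+\dim\H^0(K,H)-\rk\Pic(Y_v).$$
\end{prop}

\begin{proof}
We can assume that $p$ is odd and unramified in $k$, and that $X_K$ has a smooth projective model $\X$ over $\O_K$ whose special fibre $Y=Y_v$ satisfies
$$\H^1(Y,\O)=\H^0(Y,\Omega^1)=0,\qquad \dim\H^2(Y,\O)=p_g.$$
Then $\Pic(Y)$ has no $p$-torsion. We compute the flat cohomology of $\mu_p$ as the \'etale hypercohomology of the complex $\G_m\xrightarrow{p}\G_m$.

Let $\mathcal Z$ be flat and projective over $\O_K$, with special fibre $Z_0$. In a strictly henselian local ring of $\mathcal Z$ at a point of $Z_0$, the $p$-th power map is a bijection from $1+p\O$ to $1+p^2\O$. The quotient of these two groups is $\O/p$. By proper base change we get exact sequences, functorial in $\mathcal Z$,
\begin{equation}\label{e2}
\H^{j-1}(Z_0,\O)\to\H^j_\fl({\mathcal Z},\mu_p)\to\H^j_\fl(Z_0,\mu_p)\to\H^j(Z_0,\O),
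\end{equation}
which fit into a long exact sequence. Writing $\Phi^j=\H^j_\fl(\X,\mu_p)$, we obtain
$$0\to\Phi^2\to\H^2_\fl(Y,\mu_p)\to\H^2(Y,\O)\to\Phi^3\to\H^3_\fl(Y,\mu_p)\to0.$$
Let $\Lambda\subset\Phi^3$ be the inverse image of the subgroup $\Br(Y)/p$ of $\H^3_\fl(Y,\mu_p)$. The group $\H^2_\fl(Y,\mu_p)$ is an extension of $\Br(Y)[p]$ by $\Pic(Y)/p$, and $\Br(Y)[p]$ has the same order as $\Br(Y)/p$. Therefore
$$\dim\Lambda=[K:\Q_p]\,p_g+\dim\Phi^2-\rk\Pic(Y).$$
If ${\mathcal Z}\subset\X$ is the closure of a curve, then $\H^2(Z_0,\O)=0$. Also $\Br(Z_0)=0$, because $Z_0$ is a projective curve over a finite field \cite[Thm. 5.6.1]{CS}. By (\ref{e2}) the elements of $\Lambda$ vanish on $\mathcal Z$. Thus $\Lambda$ maps to $\Lambda_v$.

It remains to show that $\Phi^3\to\H^3(X_K,\mu_p)$ is injective and that $\Phi^2\to\H^0(K,H)$ is surjective. Let $j:X_K\to\X$ be the inclusion, and let $\mathcal Q$ be the cone of the map from $[\G_m\to\G_m]$ to $Rj_*\mu_p$. It is supported on $Y$ and has no cohomology in degrees $\leq0$. Its cohomology sheaves in degrees $1$ and $2$ are $\Z/p$ and $R^2j_*\mu_p$.

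We claim that the last sheaf is $\Omega^1_Y$. Over $K'=K(\mu_p)$ the sheaf $R^2j_*\mu_p^{\otimes2}$ has a filtration with
$${\rm gr}^0=\Omega^2_{Y,\log}\oplus\Omega^1_{Y,\log},\qquad {\rm gr}^i=\Omega^1_Y\quad(1\leq i\leq p-1),$$
and no other graded pieces \cite[Cor. 1.4.1]{BK}. The piece ${\rm gr}^i$ is generated by the symbols $\{1+\varpi^ix,y\}$, where $\varpi^{p-1}=-p$. Hence $\Gal(K'/K)$ acts on it by the $i$-th power of the cyclotomic character, and it acts trivially on ${\rm gr}^0$. The sheaf $R^2j_*\mu_p$ over $K$ is the eigenspace of the cyclotomic character, so it is ${\rm gr}^1$. This proves the claim.

Since $\H^0(Y,\Omega^1)=0$ and $\H^1(Y,\O)=0$, we get $\H^2({\mathcal Q})=\H^1(Y,\Z/p)=\Z/p$. The group $\Br(K)[p]$ maps onto this group. The exact sequence
$$\Phi^2\to\H^2(X_K,\mu_p)\to\H^2({\mathcal Q})\to\Phi^3\to\H^3(X_K,\mu_p)$$
now gives the injectivity, and shows that $\H^2(X_K,\mu_p)$ is generated by $\Phi^2$ and $\Br(K)[p]$. Finally, $\H^2(X_K,\mu_p)$ surjects onto $\H^0(K,H)$, because $\H^1(\ov X,\mu_p)=0$ and $K$ has cohomological dimension $2$.
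\end{proof}

\section{Abelian varieties of $\GL_2$-type, Shimura curves and $K_1$}\label{s3}

In this section $A$ is an abelian variety of $\GL_2$-type without CM over a totally real field $k$. After an isogeny we can assume that $\O_L\subset\End(A)$.

\begin{sect}\label{gl2}
At a real place, complex conjugation commutes with $L$ and exchanges the two Hodge types. So for each embedding of $L$ the corresponding two-dimensional part of $\H^1(A)$ has Hodge numbers $(1,1)$, and complex conjugation acts on it with eigenvalues $1$ and $-1$. Thus the $\lambda$-adic representations $V_\lambda(A)$ are regular and totally odd. By Faltings \cite{Fa} they are absolutely irreducible over every finite extension $F$ of $k$. For a given $F$ the same is true of $A[\lambda]$ for almost all $\lambda$, by the finite coefficients version of his theorem \cite[Sect. 5.4]{Z}.

Let $v$ be a finite place. Since $L$ acts on the toric part of the reduction, $A$ has either potentially good or potentially totally toric reduction at $v$. In the second case we put $\L_v=0$.

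In the first case let $\ov A_v$ be the reduction over an algebraic closure of the residue field, and let ${\mathcal D}_v$ be the centralizer of $L$ in $\End(\ov A_v)\otimes\Q$. By Tate's theorem it is a quadratic \'etale algebra or a quaternion algebra over $L$. The group $\Ga_v$ acts on it through a finite quotient, see \cite{ST}. Let $\L_v$ be the space of $\Ga_v$-invariant trace-free elements of ${\mathcal D}_v$. The algebra of invariants $L\oplus\L_v$ is semisimple, so that $\dim_L\L_v$ is $0$, $1$ or $3$.

Let $\sum a_i\otimes b_i\in L\otimes L$ be the idempotent attached to the multiplication map. For an endomorphism $x$ of $A$ or of $\ov A_v$ put $\pr(x)=\sum b_ixa_i$. This is a projection onto the centralizer of $L$. It preserves traces, and
\begin{equation}\label{e3}
\pr(ax)=\pr(xa)=a\,\pr(x)\qquad(a\in L).
\end{equation}
We write $x^0$ for the trace-free part of $\pr(x)$ over $L$. At a place $v$ of good reduction, $\Fr_v$ denotes the Frobenius endomorphism.
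\end{sect}

\begin{lem}\label{dims}
Let $v$ be a place above $p$. Then $\H^0(k_v,\ad_\ell(A))=\L_v\otimes\Q_\ell$ for $\ell\neq p$, and $D_\cris(\ad_p(A))^{\varphi=1}=\L_v\otimes\Q_p$. For almost all $\ell$ the space $\H^0(k_v,\ad(A[\ell]))$ has dimension $\dim_\Q\L_v$ over $\F_\ell$.
\end{lem}

\begin{proof}
Let $K/k_v$ be a finite Galois extension over which $A$ has good or split toric reduction. It suffices to compute over $K$ and then take the invariants of $\Gal(K/k_v)$.

For good reduction the first two statements are Tate's theorem and its version for Dieudonn\'e modules \cite{Ta,WM}. The third holds because the Frobenius endomorphism either lies in $\O_L$ or has non-zero discriminant over $L$.

For toric reduction the monodromy operator is an isomorphism between the two graded pieces, each of which has rank one over $L$, and Frobenius distinguishes these pieces. So an $L$-linear endomorphism commuting with both operators is a scalar. This applies to the $\ell$-adic representations, to the semistable Dieudonn\'e module, and to $A[\ell]$ for almost all $\ell$.
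\end{proof}

We call $A$ {\sl modular} over a totally real field $F$ if the representations $V_\lambda(A_F)$ come from a Hilbert eigenform of parallel weight $2$. By cyclic base change and descent, modularity passes in both directions through a solvable Galois extension of totally real fields.

\begin{lem}\label{fields}
Assume that $k=\Q$, or that $k/\Q$ is Galois of odd degree and $\dim A$ is odd. Let $v$ be a place with $\L_v\neq0$. Then there are a totally real field $F\supset k$ of odd degree $[F:\Q]>1$ and a place $w$ of $F$ above $v$, such that $A$ is modular over $F$, has good reduction at $w$, and $\L_v=L\cdot\Fr_w^0$.
\end{lem}

\begin{proof}
We first find a totally real field $F_0\supset k$ of odd degree, over which $A$ is modular, and a place $w_0$ of $F_0$ above $v$ with $\dim_L\L_{w_0}\neq3$.

If $k=\Q$, we take $F_0=\Q$, which is possible by \cite{Ri,KW}. Suppose that $\dim_L\L_v=3$. By Lemma \ref{dims} the representation $\ad_p(A)$ is crystalline over $\Q_p$, with $\varphi=1$. Then the non-zero subspace ${\rm Fil}^1$ is stable under $\varphi$, which contradicts weak admissibility. This argument is due to Coleman and Edixhoven \cite{CE}.

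In the other case $A$ is modular over a totally real Galois extension of $k$, by \cite[Thm. 5.4.1]{BGGT}. Let $F_0$ be the fixed field of a Sylow $2$-subgroup of the Galois group. Then $A$ is modular over $F_0$. Since $[F_0:k]$ is odd, some place $w_0$ above $v$ has odd residue degree over $\Q$. So the order $q$ of its residue field is not a square. Over a totally ramified extension of the completion, $A$ has good reduction. If $\dim_L\L_{w_0}=3$, the Frobenius endomorphism of this reduction is central in the quaternion algebra ${\mathcal D}_v$, and so lies in $L$. Its norm to $\Q$ is $\pm q^{(\dim A)/2}$, which is absurd.

Let $K$ be the completion of $F_0$ at $w_0$. We now know that $\L_v=\L_{w_0}$ is a line over $L$. So $\Gal(\ov K/K)$ acts on $V_\lambda(A)$, where $\lambda$ is prime to $v$, through the units of the commutative algebra $(L\oplus\L_v)\otimes_LL_\lambda$. By Lemma \ref{dims} it does not act by scalars. View this action as a character $\chi$ of $K^\times$. The uniformizers generate $K^\times$, so $\chi(\varpi)$ is not a scalar for some uniformizer $\varpi$. Let $K'/K$ be the abelian extension whose norm group is generated by $\varpi$ and $\O_K^\times\cap\ker\chi$. Over $K'$ the reduction of $A$ is good, and the trace-free part of Frobenius spans $\L_v$.

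Write $K'/K$ as a tower of cyclic extensions of prime degree. By the Grunwald--Wang theorem, a step of odd degree is a completion of a cyclic extension of the same degree, which is totally real. By weak approximation, a quadratic step is a completion of a totally real cubic extension. In this way we obtain a field $F\supset F_0$ of odd degree with a place $w$ such that $F_w=K'$. Each step has a solvable totally real Galois closure, so $A$ is modular over $F$. If $F=\Q$, we replace it by a cyclic cubic field in which $w$ splits.
\end{proof}

\begin{sect}\label{symbol}
Let $A^t$ be the dual abelian variety, and put $P=A^t\times A$. Let $K$ be a finite extension of $k_v$ over which $A$ has good reduction. Consider a smooth projective curve $Z$ over $K$, possibly disconnected, morphisms $f':Z\to A^t$ and $f:Z\to A$, and an invertible rational function $u$ on $Z$. Choose a normal projective model of $Z$ to which $f'$ and $f$ extend. Let $Z_\nu$ be the normalized components of its special fibre, with the induced maps $f'_\nu$ and $f_\nu$. Define
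$$\langle f',f;u\rangle=\sum_\nu\ord_\nu(u)\,(f_\nu)_*\circ(f'_\nu)^*\in\End(\ov A_v),$$
where each composition goes through $\Pic^0(Z_\nu)$.

Up to sign, this is the K\"unneth component in $\H_1\otimes\H_1$ of the vertical part of the divisor of the chain $(f',f)_*(Z,u)$. It does not depend on the model. It is additive in each argument, and is zero if $f'$ or $f$ is geometrically locally constant. For $a,b\in\O_L$ we have $\langle a^tf',bf;u\rangle=b\,\langle f',f;u\rangle\,a$. If $\pi:Z'\to Z$ is finite, then
\begin{equation}\label{e4}
\langle f'\pi,g;\pi^*u\rangle=\langle f',\Tr_\pi g;u\rangle,\qquad
\langle g',f\pi;\pi^*u\rangle=\langle\Tr_\pi g',f;u\rangle .
\end{equation}
Indeed, let $\nu'$ run over the components above $\nu$, with ramification indices $e_{\nu'}$. Then $\ord_{\nu'}(\pi^*u)=e_{\nu'}\ord_\nu(u)$, and the reduction of $\Tr_\pi g$ is $\sum e_{\nu'}\Tr\,g_{\nu'}$.

Adding up the elements $e(K/k_v)^{-1}\langle f',f;u\rangle^0$ over the terms of a chain, we obtain a homomorphism
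$$\partial_v:M(P)\to\L_v$$
with finitely generated image. We put $\partial_v=0$ at the potentially toric places.

The motive $\ad(A)(1)$ is a summand of $h_2(P)$, so the \'etale regulator gives a map $\reg_\ell:M(P)\to\H^1(k,\ad_\ell(A)(1))$. Regulators commute with correspondences and with traces. At a place of good reduction prime to $\ell$, the residue of the regulator is, up to sign, the cohomology class of the boundary \cite{Fl,We}. Thus for $v\nmid\ell$ the restriction of $\reg_\ell(c)$ to the inertia group of $K$ is the tame character of $k_v$ multiplied by $\pm\partial_vc$. In particular, $\partial_v$ does not depend on $K$, and for a finite extension $F/k$ we have
\begin{equation}\label{e5}
\partial_v(\Tr_{F/k}\,c)=\sum_{w|v}e(w/v)^{-1}\,\Tr_{F_w/k_v}(\partial_wc).
\end{equation}
\end{sect}

\begin{prop}\label{flach}
Let $F$ be a totally real field of odd degree $[F:\Q]>1$ over which $A$ is modular, and let $w_1$ be a place of $F$ where $A$ has good reduction. There are an element $\kappa\in L^\times$ and a set $\Sigma$ of places of good reduction, containing $w_1$ and almost all places of $F$, with the following property. For every ${\mathfrak q}\in\Sigma$ and every $b\in\O_L$ there is an element $c\in M(P_F)$ such that
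$$\partial_{\mathfrak q}c=b\kappa\,\Fr^0_{\mathfrak q},\qquad \partial_wc=0\ \text{ for all }w\neq{\mathfrak q}.$$
\end{prop}

\begin{proof}
{\sl Step 1: the Shimura curve.} Take the quaternion algebra over $F$ which is split at all finite places and at exactly one real place. Let $C$ be its Shimura curve of level $U=\prod U_w\subset\GL_2(\widehat\O_F)$. We take $U$ so small that the corresponding Fuchsian groups are torsion-free. Then $C$ is smooth and projective, and its geometric components all have the same genus, which is at least $2$. Put $J=\Pic^0(C)$.

If $U_{\mathfrak q}$ is maximal, let $C'$ be the curve with Iwahori level at $\mathfrak q$. Its two projections $p_1,p_2:C'\to C$ are \'etale, and $T_{\mathfrak q}=p_{2*}p_1^*$. Let $\T$ be the ring generated by these correspondences and by the automorphisms coming from the centre, taken modulo those $T$ for which $T$ and its transpose $T^t$ act as zero on the Picard scheme of $C$. The canonical classes of the geometric components span a $\T$-stable subgroup of $\Pic(\ov C)$, which is rationally complementary to $J$. Hence $\T$ is a commutative ring, finitely generated as a group, and $\T\otimes\Q$ is a product of fields.

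By the Jacquet--Langlands correspondence, \cite{Ca2} and \cite{Fa}, we can choose $U$, maximal at $w_1$, so that there are a non-zero homomorphism $\psi:J\to A_F$ and a ring homomorphism $a:\T\to\O_L$ with $\psi T=a(T)\psi$. Consider the $L$-linear form $\iota\mapsto\pr(\psi\iota)\in L$ on $\Hom(A_F,J)\otimes\Q$. It is non-zero, because $\psi\iota$ can be a non-zero idempotent and $\pr$ preserves traces. This form is an eigenvector for $\T$, which acts semisimply. So it is non-zero on some $\iota:A_F\to J$ with $T\iota=\iota\,a(T)$.

Define $j:C\to J$ by $j(x)=\deg(K_x)\,x-K_x$, where $K_x$ is the canonical class of the geometric component of $x$. This map commutes with finite \'etale correspondences. Put $\phi=\psi j$ and $\phi'=\iota^tj$, and extend these maps additively to divisors. Then
\begin{equation}\label{e6}
\phi(Tx)=a(T)\phi(x),\qquad\phi'(T^tx)=a(T)^t\phi'(x),\qquad\kappa_0:=\pr(\phi_*\phi'^*)\neq0.
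\end{equation}
Let $\Sigma$ be the set of places where $U$ is maximal and $A$ has good reduction.

The homomorphism $\alpha\otimes\beta\mapsto a(\alpha)a(\beta)$ determines an idempotent of $\T\otimes\T\otimes\Q$. A suitable multiple of it lifts to an element $e=\sum\alpha_i\otimes\beta_i$ of $\T\otimes\T$ such that
\begin{equation}\label{e7}
e\cdot(1\otimes T)=e\cdot(T\otimes1)\ \text{ for all }T\in\T,\qquad n_0:=\sum a(\alpha_i)a(\beta_i)\in\Z\setminus\{0\}.
\end{equation}
We represent the $\alpha_i$ and $\beta_i$ by integral combinations of finite \'etale correspondences.

\smallskip
{\sl Step 2: the cycle.} Fix ${\mathfrak q}\in\Sigma$ and write $T=T_{\mathfrak q}$. Choose a rational differential $s$ on $C$ with divisor $\sum n_xx$, and put
$$u=p_1^*s/p_2^*s .$$
Let $z$ be the chain $(p_1,p_2)_*(C',u)$ on $C\times C$. Since $p_1$ and $p_2$ are \'etale,
$${\rm div}(z)=\sum_xn_x\Tr_{F(x)/F}\big(x\times Tx-T^tx\times x\big).$$
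So the divisor of $z'=\sum(\alpha_i^t\times\beta_i)_*z$ is a combination of traces of the zero-cycles
$$\sum_i\big(\alpha_i^tx\times\beta_iTx-\alpha_i^tT^tx\times\beta_ix\big).$$
By (\ref{e7}) the corresponding element of $\Pic(C_{F(x)})\otimes\Pic(C_{F(x)})$ is zero. Hence each of these zero-cycles is a sum of products of two divisors, one of which is principal. Therefore ${\rm div}(z')={\rm div}(z'')$ for a chain $z''$ supported on fibres of the two projections of $C\times C$. We define
$$c_0=(\phi'\times\phi)_*(z'-z'')\in M(P_F).$$

Let $w$ be a place of potentially good reduction, and let $K/F_w$ be as in \ref{symbol}. The chain $z''$ does not contribute to $\partial_wc_0$. By (\ref{e4}) and (\ref{e6}), the $i$-th term of $z'$ contributes $a(\beta_i)\langle\phi'p_1,\phi p_2;u\rangle a(\alpha_i)$. Using (\ref{e3}) we get
$$e(K/F_w)\,\partial_wc_0=n_0\,\theta_w,\qquad\text{where }\ \theta_w=\langle\phi'p_1,\phi p_2;u\rangle^0 .$$

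Two remarks allow us to compute $\theta_w$. First, $s$ can be replaced by any rational differential on $C_K$ that is non-zero on each component. Indeed, by (\ref{e4}) and (\ref{e6}), replacing $s$ by $hs$ changes $\langle\phi'p_1,\phi p_2;u\rangle$ by
$$a(T)\langle\phi',\phi;h\rangle-\langle\phi',\phi;h\rangle a(T),$$
and this is killed by $\pr$. Second, we can shrink $U$ away from $\mathfrak q$ and pull back $\phi$, $\phi'$ and $s$. By (\ref{e4}) this multiplies both $\theta_w$ and $\kappa_0$ by the degree of the covering. So we can assume that $U$ is small enough away from $w$ and $\mathfrak q$ for the results on integral models quoted below.

\smallskip
{\sl Step 3: the places $w\neq{\mathfrak q}$.} Let $C_\flat$ and $C'_\flat$ be the curves obtained from $C$ and $C'$ by replacing $U_w$ with $\GL_2(\O_w)$. They have smooth projective models ${\mathcal C}_\flat$ and ${\mathcal C}'_\flat$ over $\O_w$, on which $p_1$ and $p_2$ are finite and \'etale \cite{Ca1}. Choose a normal model of $C'_K$ which maps to ${\mathcal C}'_\flat$ and to which $\phi'p_1$ and $\phi p_2$ extend. The generic points of its special fibre map to a finite subset $\Xi$ of ${\mathcal C}'_\flat$.

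Take for $s$ the pull-back of a differential on $C_\flat$ which generates $\Omega^1_{{\mathcal C}_\flat/\O_w}$ at all points of $p_1(\Xi)\cup p_2(\Xi)$. Then $u$ comes from a function on ${\mathcal C}'_\flat$ which is a unit along $\Xi$. So $\ord_\nu(u)=0$ for all $\nu$, and $\theta_w=0$.

\smallskip
{\sl Step 4: the place $\mathfrak q$.} Here we take $K=F_{\mathfrak q}$. By \cite{Ca1,Ja} the curve $C$ has a smooth model $\mathcal C$, with special fibre $C_0$, and $C'$ has a regular model ${\mathcal C}'$ on which $p_1$ and $p_2$ are finite and flat. The special fibre of ${\mathcal C}'$ is a reduced divisor $C_1+C_2$, and $p_i$ maps $C_i$ isomorphically onto $C_0$. The other two restrictions are purely inseparable of degree $N{\mathfrak q}$. On $C_1$ the map $p_2p_1^{-1}$ is the Frobenius morphism, up to an automorphism coming from the centre.

Let $R_i$ be the divisor of the map of dualizing sheaves $p_i^*\omega_{\mathcal C}\to\omega_{{\mathcal C}'}$. Then $R_2$ is effective with support $C_1$. The adjunction formula gives
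$$\omega_{{\mathcal C}'}\cdot C_2=\deg\omega_{C_0}+C_1\cdot C_2,$$
whereas $p_2^*\omega_{\mathcal C}\cdot C_2=\deg\omega_{C_0}$. Thus $R_2\cdot C_2=C_1\cdot C_2$. Every component $Z$ of $C_1$ meets $C_2$: otherwise $R_2\cdot Z=0$, which gives $\deg\omega_Z=N{\mathfrak q}\cdot\deg\omega_Z$, and this is impossible in genus at least $2$. It follows that $R_2=C_1$. In the same way $R_1=C_2$.

Take $s$ to be a generator of $\omega_{\mathcal C}$ at the generic points of $C_0$. Then the vertical part of the divisor of $u$ is $C_2-C_1$. Let $x_i$ be the endomorphism $(\phi p_2)_*(\phi'p_1)^*$ defined by $C_i$. By (\ref{e6}) we have $\pr(x_1)=\zeta\kappa_0\Fr_{\mathfrak q}$ for a root of unity $\zeta\in L$, and $\pr(x_1+x_2)=a(T)\kappa_0\in L$. Hence
$$\theta_{\mathfrak q}=(x_2-x_1)^0=-2\zeta\kappa_0\,\Fr^0_{\mathfrak q}.$$
We can therefore take $\kappa=-2n_0\kappa_0$ and $c=(1\times b\zeta^{-1})_*c_0$.
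\end{proof}

\begin{cor}\label{cycles}
Under the assumptions on $k$ and $A$ made in Lemma $\ref{fields}$, the following holds.
\begin{itemize}
\item[(i)] For every finite place $v$, the elements $c\in M(P)$ such that $\partial_wc=0$ for all $w\neq v$ have boundaries $\partial_vc$ spanning $\L_v$ over $\Q$.
\item[(ii)] There are a finite extension $F/k$ and an element $\kappa\in L^\times$ such that, for almost all places $v$ lying under a place of $F$ of degree one over $k$, these boundaries include $\O_L\kappa\,\Fr^0_v$.
\end{itemize}
\end{cor}

\begin{proof}
Apply Proposition \ref{flach} to the fields given by Lemma \ref{fields}, take the trace to $k$, and use (\ref{e5}). For (ii) we use any one of these fields. There is at least one, since $\L_v\neq0$ at places of good reduction.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s4}

\begin{sect}\label{setup}
Put $P_i=A_i^t\times A_i$. Non-zero multiples of the given isomorphism and of its inverse are induced by correspondences with integral coefficients. These define maps
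$$\gamma:\bigoplus M(P_i)\to M(X)^m,\qquad\gamma':M(X)^m\to\bigoplus M(P_i),$$
compatible with the regulators. In cohomology they vanish on the complements of the $\ad(A_i)$ and of $t(X)$, respectively. By comparison with Betti cohomology, they also induce isomorphisms modulo $p$ for almost all $p$. By \ref{gl2}, the module $V$ of \ref{local} has dimension $3p_g$, and its invariants under a complex conjugation have dimension $p_g$. For a finite place $v$ put
$$d_v=\frac1m\sum_i\dim_\Q\L_v(A_i).$$
By Lemma \ref{dims} this is the dimension of $V_\ell(X)^{\Ga_v}$ for $v\nmid\ell$.

Let $k'/k$ be a finite Galois extension such that $\NS(\ov X)$ is generated by divisors defined over $k'$. We call {\sl decomposable} the sums of elements $\Tr_{k'/k}(Z,a)\in M(X)$, where $Z$ is such a divisor and $a\in k'^\times$. Let $S_0$ be a finite set of places which contains the real places, the places ramified in $k'$, and the places of bad reduction of the $A_i$, and outside which $X$ has a smooth projective model.
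\end{sect}

\begin{lem}\label{coker}
The cokernel of $(\ref{bd})$ is torsion. For $v\notin S_0$ we have
$$\rk\Pic(Y_v)=\rk\NS(\ov X)^{\Ga_v}+d_v,$$
and $\Br(Y_v)$ is finite if $v\nmid2$.
\end{lem}

\begin{proof}
Let $v\notin S$, and let $\ell$ be prime to $v$. The group $\Pic(Y_v)$ is finitely generated, and $\Pic(Y_v)\otimes\Q_\ell$ embeds into
$$\H^2(\ov X,\Q_\ell(1))^{\Ga_v}=(\NS(\ov X)^{\Ga_v}\otimes\Q_\ell)\oplus V_\ell(X)^{\Ga_v}.$$
We show that this space is spanned by the boundaries of those elements of $M(X)$ whose boundary is zero at all other places outside $S$. For the first summand we use the decomposable elements such that the divisor of $a$ is supported above $v$.

For the second summand we use the components of $\gamma(c)$, with $c$ as in Corollary \ref{cycles} (i). Since $V_\ell(X)$ is unramified at the places of good reduction prime to $\ell$, the $A_i$ have potentially good reduction outside $S$. By the description of residues in \ref{symbol}, the boundaries of our elements at $v$ span $V_\ell(X)^{\Ga_v}$, and their boundaries at the other places are torsion. Only finitely many of the latter are non-zero, so they vanish after multiplication by a non-zero integer.

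This proves the first two statements, and also the Tate conjecture for $Y_v$. The finiteness of $\Br(Y_v)$ follows from \cite[Thm. 4.1]{Mil}.
\end{proof}

Now fix a prime $p$, and let $R$ and $V$ be as in \ref{local}. Let $S$ be the union of $S_0$ and the places above $p$, and let $\Ga_S$ be the Galois group of the maximal extension of $k$ unramified outside $S$. Put
$$d=\sum_{v\in S,\ v\nmid\infty}d_v,\qquad d'=\rk\big(\NS(\ov X)\otimes\O_{k',S}^\times\big)^{\Gal(k'/k)}.$$
Kummer theory gives $\dim\H^1(\Ga_S,\NS(\ov X)\otimes R(1))=d'$. For $R=\F_p$ we exclude here the primes dividing $[k':k]$, the class number of $k'$, the number of roots of unity in $k'$, or the order of $\NS(\ov X)_\tors$.

For $v\in S$ not above $p$ we put $\Lambda_v=0$. Define
\begin{align*}
\Sel^*&=\{b\in\H^1(\Ga_S,V)\mid b_v\in\Lambda_v\text{ for all }v\in S\},\\
\Sel&=\{\xi\in\H^1(\Ga_S,V(1))\mid\xi_v\perp\Lambda_v\text{ for all }v\in S\}.
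\end{align*}

\begin{lem}\label{dual}
We have $\Sel^*=0$ for all $p$ if $R=\Q_p$, and for almost all $p$ if $R=\F_p$.
\end{lem}

\begin{proof}
Let $b\in(\Sel^*)^m$. The adjoint of $\gamma$, with respect to the intersection form and the trace forms, identifies $V^m$ with the sum of the realizations of the $\ad(A_i)$. Fix $A=A_i$, and let $b'$ be a cocycle representing the corresponding component of $b$. We must show that $b'$ is a coboundary. Let $\rho$ be the representation of $\Ga$ on $V_p(A)$, respectively on $A[p]$. Let $F$ and $\kappa$ be as in Corollary \ref{cycles} (ii). If $R=\F_p$, we assume that $p$ is prime to $2[F:k]$, to $\kappa$ and to the discriminant of $L$.

Let $v\notin S$ be a place as in that corollary, and let $c$ have boundary $\beta\kappa\,\Fr_v^0$ at $v$, with $\beta\in\O_L$, and no other boundary. Let $\xi\in\H^1(k,V(1))^m$ be the regulator of $\gamma(c)$. It is unramified outside $S\cup\{v\}$. Its components at a place $w|p$ lie in $N_w$, because they are supported on curves. So the local pairings of $b$ and $\xi$ vanish at all places other than $v$. By global reciprocity the pairing at $v$ vanishes too. Up to sign it is
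$$\Tr_{L/\Q}\big(\beta\kappa\cdot{\rm tr}(b'(\sigma_v)\rho(\sigma_v))\big),$$
where $\sigma_v$ is a Frobenius element and ${\rm tr}$ is the trace over $\O_L\otimes R$. Since $\beta$ is arbitrary, ${\rm tr}(b'(\sigma_v)\rho(\sigma_v))=0$.

The places of $F$ of degree one have density one. By Chebotarev's theorem, ${\rm tr}(b'(\sigma)\rho(\sigma))=0$ for all $\sigma\in\Gal(\ov k/F)$. Thus over $F$ the first order deformation $(1+\varepsilon b')\rho$ has the same trace as $\rho$. By \ref{gl2} the two-dimensional components of $\rho$ are absolutely irreducible over $F$, so this deformation is trivial \cite[Thm. 1]{Ca3}. Since $2[F:k]$ is invertible in $R$, the cocycle $b'$ is a coboundary.
\end{proof}

\begin{lem}\label{upper}
We have $\dim\Sel\leq d$ for all $p$ if $R=\Q_p$, and for almost all $p$ if $R=\F_p$.
\end{lem}

\begin{proof}
The Poitou--Tate sequence and the Euler characteristic formula give (see \cite[Thm. 8.7.9]{NSW}; the proof for $\Q_p$-coefficients is the same)
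$$\dim\Sel^*-\dim\Sel=\dim V^\Ga-\dim V(1)^\Ga+\sum_{v\in S}\big(\dim\Lambda_v-\dim V^{\Ga_v}\big).$$
The Weil conjectures at one place show that $V(1)^\Ga=0$, with finitely many exceptions if $R=\F_p$.

A real place contributes $-p_g$ to the sum. A finite place $v\nmid p$ lies in $S_0$ and contributes $-d_v$, by Lemma \ref{dims}. A place $v|p$ contributes at least $[k_v:\Q_p]\,p_g-d_v$. For $R=\Q_p$ this follows from Proposition \ref{locQ} and Lemma \ref{dims}, and for $R=\F_p$ from Proposition \ref{locF} and Lemma \ref{coker}. In both cases the two terms coming from $\NS(\ov X)$ are equal to $\rk\NS(\ov X)^{\Ga_v}$ and cancel.

Since $k$ is totally real, the multiples of $p_g$ add up to zero. So the sum is at least $-d$, and we apply Lemma \ref{dual}.
\end{proof}

\begin{lem}\label{lower}
For every $p$ the kernel of $\N\to\CH_0(X)(p)$ contains a divisible group of corank at least $d+d'$.
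\end{lem}

\begin{proof}
The decomposable elements with $a\in\O_{k',S}^\times$ have no boundary outside $S$. Restriction to divisors of $X_{k'}$, followed by push-forward, defines a homomorphism from $M(X)$ to a finite power of the free abelian group $k'^\times/\tors$. It sends $(Z,a)$ to the elements $a^{Z\cdot Z'}$. The intersection form is non-degenerate, so this homomorphism is injective on a free group $M_1$ of rank $d'$ consisting of such elements.

By Corollary \ref{cycles} (i), there is a free subgroup of $\bigoplus M(P_i)$ of rank $md$ on which the $\partial_v$ with $v\notin S$ vanish and $(\partial_v)_{v\in S}$ is injective. Let $M_2\subset M(X)^m$ be its image under $\gamma$. After multiplication by a non-zero integer, $M_2$ has no boundary outside $S$. Each $\partial_v$ can be read off from the $\ell$-adic regulator for $v\nmid\ell$. Hence $\partial_v\gamma'\gamma$ is a non-zero multiple of $\partial_v$, and $\partial_v\gamma'$ kills the decomposable elements.

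It follows that $M_0=M_1^m\oplus M_2$ has rank $m(d+d')$, and that some homomorphism from $M(X)^m$ to a free abelian group is injective on $M_0$. Therefore $M_0\otimes\Q_p/\Z_p\to M(X)^m\otimes\Q_p/\Z_p$ has finite kernel. By (\ref{e1}) the image of this map is a subgroup of $\N^m$ which goes to zero in $\CH_0(X)^m$.
\end{proof}

\begin{proof}[End of proof of Theorem $\ref{t3}$]
By Lemmas \ref{onto} and \ref{coker}, the map $\N\to\CH_0(X)(p)$ is surjective.

Let $p$ be any prime, and take $R=\Q_p$. Let $W$ be the largest subspace of
$$\H^3(\X,\Q_p(2))=\H^1(\Ga_S,H(1))$$
whose image in $\H^3(X,\Q_p/\Z_p(2))$ lies in $\N$. The corank of $\N$ is at most $\dim W$. By \ref{bloch}, all reductions of an integral class in $W$ lie in $N\H^3$. So $W$ maps to $N_v$ for each $v|p$, and hence
$$W\subset\H^1(\Ga_S,\NS(\ov X)\otimes R(1))\oplus\Sel .$$
By Lemma \ref{upper} the corank of $\N$ is at most $d+d'$. Since $\N$ is cofinitely generated, Lemma \ref{lower} shows that $\CH_0(X)(p)$ is finite.

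Now take $R=\F_p$. For almost all $p$ we have
$$\H^3(\X,\Q_p/\Z_p(2))=\H^1\big(\Ga_S,\H^2(\ov X,\Q_p/\Z_p(2))\big),$$
and this group injects into $\H^3(X,\Q_p/\Z_p(2))$. Its $p$-torsion subgroup is $\H^1(\Ga_S,H(1))$, because the coefficient module is divisible and has no invariants. By \ref{bloch} the elements of $\N[p]$ give classes in $N\H^3(X,\F_p(2))$. As before, Lemma \ref{upper} implies that $\dim\N[p]\leq d+d'$. Hence $\N$ coincides with the divisible group of Lemma \ref{lower}, and $\CH_0(X)(p)=0$.

Thus $\CH_0(X)(p)$ is finite for all $p$ and zero for almost all $p$.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s5}

\begin{proof}[Proof of Theorem $\ref{t1}$]
By \cite[Cor. 6.4]{Mo} the surface $\ov X$ has a Shioda--Inose structure. This gives an abelian surface $B$ over $\ov\Q$ of Picard number $3$, and an isomorphism of motives $t(\ov X)\simeq t(B)$. The algebra $\End(B)\otimes\Q$ is an indefinite quaternion algebra over $\Q$, possibly split. Let $B_0$ be a simple factor of $B$.

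Since $X$ is defined over $\Q$, all Galois conjugates of $B$ have the same transcendental Hodge structure. The Kuga--Satake variety of this Hodge structure is isogenous to a power of $B_0$. So $B_0$ is isogenous to each of its conjugates, and by the Skolem--Noether theorem the isogenies can be chosen compatible with endomorphisms. By the theorems of Ribet \cite{Ri} and Pyle \cite{Py}, there are an abelian variety $A$ over $\Q$ and a field $L\subset\End(A)\otimes\Q$ of degree $\dim A$, such that $\ov A$ is isogenous to a power of $B_0$. The algebra $\End(\ov A)\otimes\Q$ is central simple of degree $\dim A$ over $\Q$. Hence $A$ is of $\GL_2$-type without CM.

The Hodge group of $B_0$ is a form of ${\rm SL}_2$. If $\mathfrak g$ is its Lie algebra, the Hodge structures of $t(X)$ and $\ad(A)$ are $\mathfrak g$ and ${\mathfrak g}\otimes L$. All Hodge classes on the powers of $B_0$ are algebraic, see \cite{MZ}. Therefore $I=\Hom(t(\ov X),\ad(\ov A))$ is a line over $L$, and the natural map $t(\ov X)\otimes I\to\ad(\ov A)$ is an isomorphism.

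The group $\Ga$ acts on $I$ by a character $\chi$. The $L$-valued trace form on $\ad(A)$ is the product of the intersection form on $t(X)$ and a Galois invariant quadratic form on $I$, so $\chi^2=1$. Both $V_\ell(X)$ and the $\lambda$-adic realizations of $\ad(A)$ have determinant $1$, so $\chi^3=1$. Thus $\chi=1$, and $t(X)^{\oplus[L:\Q]}\simeq\ad(A)$ over $\Q$. It remains to apply Theorem \ref{t3}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t2}$]
The curve $D$ has genus $n-1$, and $D/\mu_n={\bf P}^1$. The involution $\sigma(x,y)=(-x,1/y)$ has two fixed points, so the Jacobian $A$ of $D/\sigma$ has dimension $(n-1)/2$. Let $k$ and $L$ both denote the real subfield of $\Q(\zeta_n)$. It is cyclic of odd degree $(n-1)/2$. The correspondence $\zeta_n+\zeta_n^{-1}$ defines an embedding of $L$ into $\End(A_k)\otimes\Q$.

Modulo a prime factor of $\tau$ not dividing $2n$, the branch points $\tau$ and $-\tau$ come together, and their exponents add up to zero. So the stable reduction of $D$ consists of two rational curves meeting in $n$ points. Hence $A$ has potentially toric reduction, and $A_k$ is of $\GL_2$-type without CM.

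The group algebra of the dihedral group $G(\ov\Q)$ acts on $\H^1(\ov D)$ through its simple factor ${\rm M}_2(L)$. In particular, $\H^1(X,\O)=0$. By Morita equivalence, restriction to the $\sigma$-invariants identifies the $G$-equivariant endomorphisms of $h_1(D)$ with the $L$-linear endomorphisms of $h_1(A)$. This identification is defined over $k$. Thus $h^2(X_k)(1)$ is the sum of $\ad(A_k)$ and of the classes of divisors. The latter come from $L$, from the two rulings of $D\times D$, and from the exceptional curves. Since $A$ has no CM, $\ad(A_k)$ contains no divisor classes. So $t(X_k)\simeq\ad(A_k)$ and $p_g=(n-1)/2$.

By Theorem \ref{t3} the group $\CH_0(X_k)_\tors$ is finite, and the cokernel of (\ref{bd}) for $X_k$ is torsion. Taking traces from $k$ to $\Q$, we see that $\CH_0(X)_\tors$ has finite exponent and that the cokernel of (\ref{bd}) for $X$ is torsion. By Lemma \ref{onto} each group $\CH_0(X)(p)$ is cofinitely generated. Hence $\CH_0(X)_\tors$ is finite.

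It remains to check that $X$ is of general type. The exponents at the four branch points are $\pm1$ and $\pm2$. So $(\ov D\times\ov D)/G$ has two cyclic quotient singularities of each of the types
$$\tfrac1n(1,1),\qquad\tfrac1n(1,-1),\qquad\tfrac1n(1,2),\qquad\tfrac1n(1,-2).$$
They are resolved by chains of $1$, $n-1$, $2$ and $(n-1)/2$ curves, respectively. The remaining singularities are four nodes. There are thus $3n+7$ exceptional curves, and $\H^2(\ov D\times\ov D)^G$ has dimension $2n$. The topological Euler characteristic of $X$ is therefore $5n+9$, and Noether's formula gives
$$K_X^2=6(n+1)-(5n+9)=n-3>0.$$
Since also $p_g>0$, the surface $X$ is of general type.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M. Asakura and S. Saito, {\em Surfaces over a $p$-adic field with infinite torsion in the Chow group of $0$-cycles}. Algebra Number Theory {\bf 1} (2007).

\bibitem{BGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, {\em Potential automorphy and change of weight}. Ann. Math. {\bf 179} (2014).

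\bibitem{BK} S. Bloch and K. Kato, {\em $p$-adic \'etale cohomology}. Publ. Math. IHES {\bf 63} (1986).

\bibitem{Ca1} H. Carayol, {\em Sur la mauvaise r\'eduction des courbes de Shimura}. Compositio Math. {\bf 59} (1986).

\bibitem{Ca2} H. Carayol, {\em Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}. Ann. Sci. ENS {\bf 19} (1986).

\bibitem{Ca3} H. Carayol, {\em Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}. Contemp. Math. {\bf 165} (1994).

\bibitem{CE} R. Coleman and B. Edixhoven, {\em On the semi-simplicity of the $U_p$-operator on modular forms}. Math. Ann. {\bf 310} (1998).

\bibitem{CT} J-L. Colliot-Th\'el\`ene, {\em Cycles alg\'ebriques de torsion et $K$-th\'eorie alg\'ebrique}. Springer Lecture Notes in Math. {\bf 1553} (1993).

\bibitem{CR} J-L. Colliot-Th\'el\`ene and W. Raskind, {\em Groupe de Chow de codimension deux des vari\'et\'es d\'efinies sur un corps de nombres: un th\'eor\`eme de finitude pour la torsion}. Inv. Math. {\bf 105} (1991).

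\bibitem{CS} J-L. Colliot-Th\'el\`ene and A.N. Skorobogatov, The Brauer--Grothendieck group. Springer, 2021.

\bibitem{E} N. Elkies, {\em Shimura curve computations via K3 surfaces of N\'eron--Severi rank at least $19$}. In: Algorithmic number theory (ANTS VIII), Springer, 2008.

\bibitem{Fa} G. Faltings, {\em Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}. Inv. Math. {\bf 73} (1983).

\bibitem{Fl} M. Flach, {\em A finiteness theorem for the symmetric square of an elliptic curve}. Inv. Math. {\bf 109} (1992).

\bibitem{Ja} F. Jarvis, {\em Mazur's principle for totally real fields of odd degree}. Compositio Math. {\bf 116} (1999).

\bibitem{KW} C. Khare and J-P. Wintenberger, {\em Serre's modularity conjecture}. I, II. Inv. Math. {\bf 178} (2009).

\bibitem{La} A. Langer, {\em Selmer groups and torsion zero cycles on the selfproduct of a semistable elliptic curve}. Doc. Math. {\bf 2} (1997).

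\bibitem{La2} A. Langer, {\em $0$-cycles on the elliptic modular surface of level $4$}. T\^ohoku Math. J. {\bf 50} (1998).

\bibitem{LR} A. Langer and W. Raskind, {\em $0$-cycles on the self-product of a CM elliptic curve over $\Q$}. J. reine angew. Math. {\bf 516} (1999).

\bibitem{LS} A. Langer and S. Saito, {\em Torsion zero-cycles on the self-product of a modular elliptic curve}. Duke Math. J. {\bf 85} (1996).

\bibitem{Mi} S. Mildenhall, {\em Cycles in a product of elliptic curves, and a group analogous to the class group}. Duke Math. J. {\bf 67} (1992).

\bibitem{Mil} J.S. Milne, {\em On a conjecture of Artin and Tate}. Ann. Math. {\bf 102} (1975).

\bibitem{MZ} B. Moonen and Yu.G. Zarhin, {\em Hodge classes on abelian varieties of low dimension}. Math. Ann. {\bf 315} (1999).

\bibitem{Mo} D. Morrison, {\em On K3 surfaces with large Picard number}. Inv. Math. {\bf 75} (1984).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, Cohomology of number fields, 2nd edition. Springer, 2008.

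\bibitem{O} N. Otsubo, {\em Selmer groups and zero-cycles on the Fermat quartic surface}. J. reine angew. Math. {\bf 525} (2000).

\bibitem{Py} E. Pyle, {\em Abelian varieties over $\Q$ with large endomorphism algebras and their simple components over $\ov\Q$}. Progr. Math. {\bf 224}, Birkh\"auser, 2004.

\bibitem{Q} C. Qiu, {\em Faber--Pandharipande cycles vanish for Shimura curves}. Preprint.

\bibitem{Ri} K. Ribet, {\em Abelian varieties over $\Q$ and modular forms}. Progr. Math. {\bf 224}, Birkh\"auser, 2004.

\bibitem{SS} S. Saito and K. Sato, {\em A $p$-adic regulator map and finiteness results for arithmetic schemes}. Doc. Math., Extra Volume Suslin (2010); arXiv math/0612081.

\bibitem{Sal} P. Salberger, {\em Torsion cycles of codimension $2$ and $\ell$-adic realizations of motivic cohomology}. In: S\'eminaire de th\'eorie des nombres, Paris 1991--92, Birkh\"auser, 1993.

\bibitem{Sch} P. Scholze, {\em $p$-adic Hodge theory for rigid-analytic varieties}. Forum Math. Pi {\bf 1} (2013); Corrigendum {\bf 4} (2016).

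\bibitem{ST} J-P. Serre and J. Tate, {\em Good reduction of abelian varieties}. Ann. Math. {\bf 88} (1968).

\bibitem{SZ} A.N. Skorobogatov and Yu.G. Zarhin, {\em A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces}. J. Algebraic Geom. {\bf 17} (2008).

\bibitem{Ta} J. Tate, {\em Endomorphisms of abelian varieties over finite fields}. Inv. Math. {\bf 2} (1966).

\bibitem{Wa} H. Wang, {\em Flach system of Jacquet--Langlands type and quaternionic period}. arXiv:2304.03077.

\bibitem{WM} W.C. Waterhouse and J.S. Milne, {\em Abelian varieties over finite fields}. Proc. Symp. Pure Math. {\bf 20} (1971).

\bibitem{We} T. Weston, {\em Algebraic cycles, modular forms and Euler systems}. J. reine angew. Math. {\bf 543} (2002).

\bibitem{Z} Yu.G. Zarhin, {\em A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}. Inv. Math. {\bf 79} (1985).

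\end{thebibliography}
\end{document}
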